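\documentclass[12pt,a4paper]{amsproc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{quest}{Question}[section]
\newtheorem{prob}[quest]{Problem}
\newtheorem{defin}[quest]{Definition}
\newtheorem{thm}[quest]{Theorem}
\newtheorem{prop}[quest]{Proposition}
\newtheorem{cor}[quest]{Corollary}
\newtheorem{lemma}[quest]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Space}{{\rm Space}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cc}{\mathfrak{c}}

\title{A space ideal with a largest operator ideal is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pietsch asked whether there is a largest operator ideal $U$ for which $\{X: Id_X\in U\}$ is a prescribed space ideal $A$. Ferenczi proved that there is none when $A$ is the class of finite dimensional spaces. We prove that there is none as soon as some Banach space not containing $\ell_\infty$ fails to embed into a member of $A$. The condition on $\ell_\infty$ is optimal, and it settles the problem for all space ideals which are stable under subspaces and omit $\ell_\infty$.

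The proof rests on a construction, in ZFC, of spaces with few operators above a given space. It also shows that every Banach space not containing $\ell_\infty$ embeds isometrically into an indecomposable space, which answers a question of Argyros and Haydon.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Operator ideals are understood in the sense of Pietsch \cite{P}. The scalar field $\K$ is $\R$ or $\C$, and all results hold in both cases. Spaces are Banach spaces, subspaces are closed, and to contain a space means to contain an isomorphic copy of it.

An operator ideal $U$ determines the class
$$\Space(U)=\{X : Id_X\in U\}.$$
The classes obtained in this way are the {\em space ideals}. Many operator ideals share the same space ideal, and \cite{P} Problem 2.2.8 asks whether one of them contains all the others. When this happens we say that the space ideal {\em has a largest operator ideal}.

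\begin{prob}[Pietsch]\label{prob} Which space ideals have a largest operator ideal?\end{prob}

Ferenczi \cite{F} proved that the class of finite dimensional spaces does not: there is no largest proper operator ideal. Building on an example of Aiena and Gonz\'alez \cite{AG}, he used the shift space $X_S$ of Gowers and Maurey \cite{GM}, whose operators form the Wiener algebra modulo strictly singular operators, to find two proper ideals whose sum contains $Id_{X_S}$. The last section of \cite{F} states Problem \ref{prob} in the above form, and singles out the class of separable Hilbertian spaces as the next case.

Our main result shows that the negative answer is the rule.

\begin{thm}\label{main} Let $A$ be a space ideal. Assume that some Banach space not containing $\ell_\infty$ embeds into no member of $A$. Then $A$ has no largest operator ideal.

More precisely, for every cardinal $\kappa$ there are at least $\kappa$ operator ideals with space ideal $A$, no two of which are contained in a common operator ideal with space ideal $A$.
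\end{thm}

Taking $c_0$, $\ell_1$ or a large $\ell_1(I)$ as the excluded space gives the following.

\begin{cor}\label{list} None of the following classes has a largest operator ideal: the Hilbertian spaces, the separable Hilbertian spaces, the superreflexive, reflexive, separable, weakly compactly generated, Asplund or weakly sequentially complete spaces, the spaces of finite cotype, the spaces with the Radon-Nikod\'ym property, the spaces not containing $c_0$, the spaces not containing $\ell_1$. The same holds for every space ideal whose members have density bounded by a fixed cardinal.
\end{cor}

Some of these cases could also be reached with previously known spaces, such as $X_S$ or the $C(K)$ spaces of Koszmider \cite{K}. The point of Theorem \ref{main} is that the excluded space is only required not to contain $\ell_\infty$, and this requirement cannot be weakened. Let $N_\infty$ be the class of spaces not containing $\ell_\infty$. A space ideal is {\em injective} if it is stable under taking subspaces.

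\begin{thm}\label{sharp} The class $N_\infty$ is a space ideal which has a largest operator ideal. Consequently:
\begin{itemize}
\item[(a)] a space $E$ embeds into some member of each space ideal having a largest operator ideal if and only if $E\in N_\infty$;
\item[(b)] an injective space ideal $A$ with $\ell_\infty\notin A$ has a largest operator ideal if and only if $A=N_\infty$.
\end{itemize}
\end{thm}

To prove Theorem \ref{main} one needs a space with few operators which contains a prescribed space $E$. A space containing $\ell_\infty$ is decomposable, and Argyros and Haydon \cite{AH} asked whether this is the only obstruction to embedding into an indecomposable space. Argyros and Raikoftsalis \cite{AR} obtained such embeddings for separable reflexive spaces. The closest result we know is due to Koszmider and Silber \cite{KS}, and covers the spaces of density at most $\cc=2^{\aleph_0}$ which do not have $\ell_\infty$ as a quotient. Indecomposable spaces of arbitrarily large density were constructed by Koszmider, Shelah and \'Swi\c{e}tek \cite{KSS} under the generalized continuum hypothesis, and they left open whether that hypothesis can be removed. Our construction uses only the usual axioms and answers both questions.

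\begin{thm}\label{indec} Every Banach space not containing $\ell_\infty$ embeds isometrically into a space on which each operator is a scalar multiple of the identity plus a strictly singular, weakly compact operator. This space is indecomposable. In particular there are indecomposable spaces of arbitrarily large density.
\end{thm}

The construction has two steps. In Section \ref{secW} a strong colouring is used to define a space $W$ on which every operator acts as an element of a group algebra on many coordinates. The use of colourings to obtain few operators comes from Shelah and Stepr\=ans \cite{SS}, see also Wark \cite{W}.

In Section \ref{secX} we enlarge $E\oplus W$ so that any operator which vanishes on many coordinates of $W$ extends from each separable subspace to $\ell_\infty$, while no copy of $\ell_\infty$ is created. Such an operator must be strictly singular. For this we glue in projective presentations of $\ell_\infty$ whose relations are perturbed by vectors of $W$ taken along the branches of a tree. The gluing is by push-outs along maps of small norm, as in Bourgain and Pisier \cite{BP} and L\'opez-Abad \cite{LA}. The use of branches is modelled on the realization of endomorphism algebras of modules by Shelah's black box, see Corner and G\"obel \cite{CoG}.

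\subsection{Background and definitions}

A space ideal is a class which contains the finite dimensional spaces and is stable under isomorphisms, finite direct sums and complemented subspaces. The operators which factor through a member of a space ideal $A$ form an operator ideal $\Op(A)$, and $\Space(\Op(A))=A$, see \cite{P} 2.2.

The strictly singular operators form an operator ideal. If $T$ is an isomorphic embedding and $S$ is strictly singular, then $T+S$ is an isomorphism on some finite codimensional subspace. If $S\in L(X)$ is strictly singular, then $Id_X-S$ is Fredholm. See \cite{LT} Section 2.c.

Let $(\delta_n)$ be the unit vectors of $\ell_\infty$. We use two classical facts about an operator $J$ defined on $\ell_\infty$.
\begin{itemize}
\item[(F1)] Either $J$ is weakly compact, or it is an isomorphism on a subspace isomorphic to $\ell_\infty$ (Rosenthal \cite{Ro}).
\item[(F2)] If $J$ is weakly compact, then it maps weakly null sequences to norm null sequences (the Dunford-Pettis property). Hence $J$ is strictly singular and $\|J\delta_n\|\to0$.
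\end{itemize}
By (F1), $Y\in N_\infty$ if and only if every operator from $\ell_\infty$ to $Y$ is weakly compact. In particular an operator on $\ell_\infty$ with separable range is weakly compact. By the Schur property, an operator from $\ell_\infty$ to $\ell_1(I)$ is compact.

When a group $G$ acts on a space by linear isometries, each $r$ in the convolution algebra $\ell_1(G)$ acts as the operator $\sum_g r(g)g$, which we also denote by $r$. The $\ell_1$-sum of copies of $Y$ indexed by $G$ is written $\ell_1(G,Y)$, and $G$ acts on it by left translation. We identify $Y$ with the summand indexed by the unit $1$ of $G$. Thus $ry=(r(g)y)_{g\in G}$ and $\|ry\|=\|r\|\,\|y\|$ for $y\in Y$.

\section{Space ideals with no largest operator ideal}\label{secP}

All the theorems above follow from the next proposition. Its proof occupies Sections \ref{secW} and \ref{secX}.

\begin{prop}\label{mainprop} Let $E\in N_\infty$ be infinite dimensional and let $G$ be a group. There is a space $X\in N_\infty$, containing $E$ isometrically, with an isometric action of $G$ such that
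\begin{itemize}
\item[(a)] $\|re\|=\|r\|\,\|e\|$ for all $r\in\ell_1(G)$ and $e\in E$;
\item[(b)] each $T\in L(X)$ has the form $T=r+S$, where $r\in\ell_1(G)$ and $S$ is strictly singular and weakly compact.
\end{itemize}
\end{prop}

By (a), no nonzero $r$ is strictly singular on $X$. So $\Phi(T)=r$ defines an algebra homomorphism $\Phi$ from $L(X)$ onto $\ell_1(G)$, whose kernel is the ideal of strictly singular operators.

\begin{proof}[Proof of Theorem \ref{indec}] We may assume that the given space is infinite dimensional. Apply Proposition \ref{mainprop} with the trivial group. If $Q$ is a projection on $X$ then $\Phi(Q)$ is $0$ or $1$. So one of $Q$ and $Id-Q$ is a strictly singular projection, and has finite rank. For the last assertion start from a large Hilbert space.
\end{proof}

We turn to Theorem \ref{main}. The plan of separating two ideals by two characters of a group algebra is taken from \cite{F}, where the group is $\mathbb Z$.

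Let $E_0\in N_\infty$ embed into no member of $A$, and put $E=E_0\oplus\ell_2\in N_\infty$. Every finite codimensional subspace of $E$ is isomorphic to $E$, and so contains $E_0$. Let $G$ be the free abelian group on $\kappa$ generators, where $\kappa$ is infinite, and let $X$ be given by Proposition \ref{mainprop}. Note that $X\notin A$.

\begin{lemma}\label{through} If $T\in L(X)$ belongs to $\Op(A)$, then $\Phi(T)=0$.\end{lemma}

\begin{proof} Otherwise $\Phi(T)$ is an isomorphism on $E$, so $T$ is an isomorphism on a finite codimensional subspace of $E$. Then $E_0$ embeds into every space through which $T$ factors.
\end{proof}

Each homomorphism $\chi:G\to\{-1,1\}$ extends to a character of $\ell_1(G)$. Let $M_\chi$ be the kernel of $\chi\circ\Phi$, which is an ideal of $L(X)$.

\begin{lemma}\label{idem} An idempotent matrix over $\ell_1(G)$ with all entries in $\ker\chi$ is zero.\end{lemma}

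\begin{proof} The Fourier transform of the matrix is a continuous function on the dual group $\T^\kappa$, whose values are idempotent complex matrices. Their rank equals their trace, so it is continuous, and it is constant because $\T^\kappa$ is connected. It vanishes at the point $\chi$. Thus the Fourier transform is zero, and so is the matrix.
\end{proof}

\begin{defin} An operator from $Y$ to $Z$ belongs to $U_\chi$ if it can be written $S+BTC$, where $S\in\Op(A)$, $C\in L(Y,X^n)$, $B\in L(X^n,Z)$, and $T\in L(X^n)$ is a matrix with entries in $M_\chi$, for some $n\in\N$.
\end{defin}

Block diagonal matrices show that $U_\chi$ is stable under sums, so it is an operator ideal.

\begin{prop}\label{spaceA} $\Space(U_\chi)=A$.\end{prop}

\begin{proof} Clearly $A\subset\Space(U_\chi)$. Conversely let $Id_Z=S+R$ with $R=BTC$ as in the definition. The operator $Q=TCB$ on $X^n$ has entries in $M_\chi$, and
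$$Q^2=TCRB=Q-TCSB.$$
Apply $\Phi$ to each entry. By Lemma \ref{through} the matrix $\Phi(Q)$ is idempotent, and by Lemma \ref{idem} it is zero. So $Q$ is strictly singular, and so is $R^2=BQTC$. Therefore
$$(Id_Z+R)S=Id_Z-R^2$$
is a Fredholm operator which belongs to $\Op(A)$. It is invertible modulo finite rank operators, so $Id_Z\in\Op(A)$ and $Z\in A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] There are $2^\kappa$ homomorphisms $\chi$. If $\chi\neq\chi'$, pick $g$ with $\chi'(g)=-\chi(g)$. Then $Id_X-\chi(g)g\in U_\chi$ and $Id_X+\chi(g)g\in U_{\chi'}$. Any ideal containing $U_\chi$ and $U_{\chi'}$ contains $Id_X$, and so its space ideal is not $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}] Let $U_\infty$ consist of the operators $T:Y\to Z$ such that $TJ$ is weakly compact for every $J:\ell_\infty\to Y$. This is an operator ideal, and $\Space(U_\infty)=N_\infty$ by (F1). If $T\notin U_\infty$, then by (F1) $T$ is an isomorphism on a copy of $\ell_\infty$. The image of this copy is complemented, so $Id_{\ell_\infty}$ factors through $T$. Hence $T$ lies in no ideal with space ideal $N_\infty$, and $U_\infty$ is the largest such ideal.

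Together with Theorem \ref{main} this gives (a). If $A$ is injective and has a largest operator ideal, then $N_\infty\subset A$ by Theorem \ref{main}. If $A$ is injective and $\ell_\infty\notin A$, then $A\subset N_\infty$. This gives (b).
\end{proof}

\section{A space defined by a colouring}\label{secW}

Fix $E$ and $G$ as in Proposition \ref{mainprop}. Choose a cardinal $\tau\geq\max(|E|,|G|,\cc)$ and put
$$\mu=(2^\tau)^+,\qquad\lambda=\mu^+.$$
Both cardinals are regular, and $\mu^{\aleph_0}=\mu$, $\lambda^{\aleph_0}=\lambda$. So a space of density at most $\mu$ has cardinality at most $\mu$, and likewise for $\lambda$. By {\em almost all} $\alpha<\lambda$ we mean all but at most $\mu$.

\subsection{The colouring}

We need one result from set theory, the principle ${\rm Pr}_1(\lambda,\lambda,\lambda,\aleph_0)$. For successors of regular uncountable cardinals it is due to Shelah, see \cite{Sh}. It is also a case of the main theorem of Rinot \cite{Ri}, since the ordinals below $\lambda$ of cofinality $\mu$ form a nonreflecting stationary set.

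\begin{thm}\label{col} There is a map $d:[\lambda]^2\to\lambda$ with the following property. For each family of $\lambda$ pairwise disjoint finite subsets of $\lambda$ and each $\gamma<\lambda$, there are distinct members $a,b$ of the family with $d(\alpha,\beta)=\gamma$ for all $\alpha\in a$ and $\beta\in b$.
\end{thm}

\begin{lemma}\label{ncol} For each such family, each $\gamma<\lambda$ and each $n\in\N$, there are distinct members $a_1,\ldots,a_n$ such that $d(\alpha,\beta)=\gamma$ whenever $\alpha$ and $\beta$ lie in different sets $a_k$.
\end{lemma}

\begin{proof} A maximal collection of disjoint pairs $\{a,b\}$ as in Theorem \ref{col} has $\lambda$ elements, since otherwise the theorem would apply to the unused members. The unions $a\cup b$ form a new family of $\lambda$ pairwise disjoint finite sets. After $m$ repetitions each set is a union of $2^m$ original members with the required property.
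\end{proof}

A finite set $F\subset\lambda$ is {\em $\gamma$-homogeneous} if $d$ equals $\gamma$ on all pairs from $F$. A singleton is $\gamma$-homogeneous for every $\gamma$. Two sets which are homogeneous for different colours have at most one common point.

\subsection{The space $W$}

Let $\Omega$ be the unit ball of $\ell_\infty$, let $P=\ell_1(\Omega)$, and let $\pi:P\to\ell_\infty$ be the canonical quotient map. Let $\mathcal H$ be the set of separable subspaces of $\ell_\infty$, and put $K_H=\pi^{-1}(H)$ for $H\in\mathcal H$. Define
$$V_0=\Big(\sum_{(i,H)\in\mu\times\mathcal H}K_H\Big)_{\ell_1},\qquad V=\ell_1(G,V_0)\supset V_0 .$$
The space $V$ has cardinality $\mu$ and is a subspace of some $\ell_1(I)$. For $v\in V_0$ define a seminorm on $V$ by
$$\rho_v(y)=\sum_{g\in G}\dist(y(g),\K v).$$
It is $G$-invariant, is dominated by the norm, and vanishes exactly on $\ell_1(G)v$. The seminorm $\rho_0$ is the norm.

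Since $\lambda\leq2^\mu$, there is a family $\mathcal B$ of at most $\mu$ subsets of $\lambda$ such that, for all $\alpha\neq\beta$, some member of $\mathcal B$ contains $\beta$ and not $\alpha$. We include $\emptyset$ and $\lambda$ in $\mathcal B$. Fix a surjection $\gamma\mapsto(v_\gamma,B_\gamma)$ from $\lambda$ onto $V_0\times\mathcal B$.

\begin{defin} $W$ is the completion of the space of finitely supported families $w=(w_\alpha)_{\alpha<\lambda}$ of vectors of $V$ under the norm
$$\|w\|=\sup\Big\{\sum_{\alpha\in F\cap B_\gamma}\rho_{v_\gamma}(w_\alpha)\ :\ \gamma<\lambda,\ F\text{ is $\gamma$-homogeneous}\Big\}.$$
\end{defin}

We have $\max_\alpha\|w_\alpha\|\leq\|w\|\leq\sum_\alpha\|w_\alpha\|$, so the embedding $e_\alpha:V\to W$ onto the coordinate $\alpha$ is isometric. The projection onto any set of coordinates is a contraction. Hence each $w\in W$ has countable support and is the unconditional sum of the vectors $e_\alpha w_\alpha$. The group $G$ acts isometrically on $W$, coordinate by coordinate.

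\begin{lemma}\label{upper} Let $y\in V$.
\begin{itemize}
\item[(a)] If $F$ is $\gamma$-homogeneous, and either $\rho_{v_\gamma}(y)=0$ or $F\cap B_\gamma=\emptyset$, then
\begin{equation}\label{c0}
\Big\|\sum_{\alpha\in F}\pm e_\alpha y\Big\|\leq\|y\|\quad\text{for all choices of signs.}
\end{equation}
\item[(b)] Each subset of $\lambda$ of cardinality $\lambda$ contains arbitrarily large finite sets $F$ satisfying \eqref{c0}.
\item[(c)] If $T:W\to Y$ is an operator and $|Y|\leq\mu$, then $Te_\alpha y=0$ for almost all $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof} (a) In the supremum defining the norm, the colour $\gamma$ contributes $0$. A homogeneous set of any other colour meets $F$ in at most one point.

(b) Apply Lemma \ref{ncol} to singletons, with a colour $\gamma$ such that $B_\gamma=\emptyset$.

(c) Otherwise $Te_\alpha y$ takes the same nonzero value for $\lambda$ many $\alpha$, which contradicts (b).
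\end{proof}

\begin{prop}\label{rigid} For each $T\in L(W)$ there are $r\in\ell_1(G)$ and $D\subset\lambda$ with $|D|=\lambda$ such that $Te_\alpha v=re_\alpha v$ for all $\alpha\in D$ and $v\in V_0$.
\end{prop}

\begin{proof} Fix a nonzero $v\in V_0$ and write $w^\alpha=Te_\alpha v$. We claim that $w^\alpha\in e_\alpha(\ell_1(G)v)$ for almost all $\alpha$.

Suppose this fails for $\lambda$ many $\alpha$. For each of them one of two cases occurs.
\begin{itemize}
\item There is $\beta_\alpha\neq\alpha$ with $w^\alpha_{\beta_\alpha}\neq0$. We then associate to $\alpha$ a pair $(0,B)$, where $B\in\mathcal B$ contains $\beta_\alpha$ and not $\alpha$.
\item We have $\rho_v(w^\alpha_\alpha)>0$. We then put $\beta_\alpha=\alpha$ and associate to $\alpha$ the pair $(v,\lambda)$.
\end{itemize}
There are only $\mu$ possible pairs. So there are $\gamma<\lambda$, $\epsilon>0$ and a set $D_0$ of cardinality $\lambda$ such that
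$$\beta_\alpha\in B_\gamma\quad\text{and}\quad\rho_{v_\gamma}(w^\alpha_{\beta_\alpha})>\epsilon\qquad(\alpha\in D_0),$$
and such that $v_\gamma=v$ or $D_0\cap B_\gamma=\emptyset$.

Apply Lemma \ref{upper}(c) to the coordinates of $T$. It shows that each ordinal is equal to $\beta_\alpha$ for at most $\mu$ many $\alpha\in D_0$. After shrinking $D_0$, we may therefore assume that the sets $\{\alpha,\beta_\alpha\}$, $\alpha\in D_0$, are pairwise disjoint. Given $n$, Lemma \ref{ncol} provides $F\subset D_0$ of cardinality $n$ such that both $F$ and $\{\beta_\alpha:\alpha\in F\}$ are $\gamma$-homogeneous. Let $\mathbb E$ denote the average over all signs $(\varepsilon_\alpha)_{\alpha\in F}$. By Lemma \ref{upper}(a) and the convexity of $\rho_{v_\gamma}$,
\begin{align*}
\|T\|\,\|v\|\geq\mathbb E\Big\|\sum_{\alpha'\in F}\varepsilon_{\alpha'}w^{\alpha'}\Big\|
&\geq\sum_{\alpha\in F}\mathbb E\,\rho_{v_\gamma}\Big(\sum_{\alpha'\in F}\varepsilon_{\alpha'}w^{\alpha'}_{\beta_\alpha}\Big)\\
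&\geq\sum_{\alpha\in F}\rho_{v_\gamma}(w^\alpha_{\beta_\alpha})\geq n\epsilon .
\end{align*}
This is false for large $n$, and the claim follows.

Since $|V_0|=\mu$, almost every $\alpha$ has the following property: for each nonzero $v\in V_0$ there is $r_{\alpha,v}\in\ell_1(G)$ with $Te_\alpha v=r_{\alpha,v}e_\alpha v$. If $v$ and $v'$ are linearly independent, linearity of $T$ gives $r_{\alpha,v}=r_{\alpha,v+v'}=r_{\alpha,v'}$. So $r_{\alpha,v}=r_\alpha$ does not depend on $v$. Finally $|\ell_1(G)|\leq\mu$, so $r_\alpha$ is constant on a set of cardinality $\lambda$.
\end{proof}

We put $X_0=\ell_1(G,E)\oplus_1W$, with the diagonal action of $G$.

\begin{lemma}\label{base} $X_0$ does not contain $\ell_\infty$.\end{lemma}

\begin{proof} It is enough to show that $\|J\delta_n\|\to0$ for each operator $J$ from $\ell_\infty$ into either summand.

If $J$ maps into $\ell_1(G,E)$, then each coordinate of $J\delta_n$ tends to $0$ in norm, by (F1) and (F2). If $\|J\delta_n\|$ did not tend to $0$, a gliding hump argument would give a subsequence equivalent to the basis of $\ell_1$. This is impossible for a weakly null sequence.

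If $J$ maps into $W$, we may compose it with the projection onto a countable set of coordinates which supports all the vectors $J\delta_n$. Each coordinate of $J$ is a compact operator into $V$. So the composition has separable range, and (F2) applies.
\end{proof}

\section{The proof of the embedding result}\label{secX}

\subsection{Definition of the space $X$}

A {\em node} is a triple $\nu=(g,\sigma,H)$, where $g\in G$, $H\in\mathcal H$ and $\sigma=(\sigma_0<\cdots<\sigma_n)$ is a finite sequence in $\lambda$. At most $\mu$ such sequences have a given last term. We can therefore choose ordinals $i(\sigma)<\mu$ which are distinct for distinct sequences with the same last term.

For a node $\nu$ as above, let $s_\nu:K_H\to W$ be the composition of three maps: the inclusion of $K_H$ in $V_0$ as the summand $(i(\sigma),H)$, then $e_{\sigma_n}$, then $g$. Let $\theta_\nu:X_0\to K_H$ be the corresponding coordinate map. Then $s_\nu$ is isometric, $\theta_\nu$ is a contraction, $\theta_\nu s_\nu=Id$, and $\theta_\nu s_{\nu'}=0$ for $\nu'\neq\nu$.

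Partition $\lambda$ into sets $I_\xi$, $\xi<\omega_1$, of cardinality $\lambda$. A {\em cell} is a pair $c=(g,\eta)$, where $g\in G$ and $\eta=(\eta_0<\eta_1<\cdots)$ is an infinite sequence in $\lambda$. Its {\em rank} is the ordinal $\xi$ such that $\eta_0\in I_\xi$. Let $\mathcal C_\xi$ be the set of cells of rank $\xi$. It has cardinality $\lambda$.

We define an increasing chain $(X_\xi)_{\xi<\omega_1}$ of spaces of cardinality $\lambda$, with coherent isometric actions of $G$. The space $X_0$ is already defined, and at limit ordinals we take the completion of the union. Assume $X_\xi$ is defined. Enumerate as $(H_b,t_b)_{b\in I_\xi}$ all pairs in which $H_b\in\mathcal H$ and $t_b:H_b\to X_\xi$ is a linear contraction. For $c=(g,\eta)\in\mathcal C_\xi$ and $b=\eta_0$, put
$$K_c=K_{H_b},\qquad \nu_n(c)=(g,(\eta_0,\ldots,\eta_n),H_b)\quad(n\geq1),$$
and define operators from $K_c$ to $X_\xi$ by
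\begin{equation}\label{attach}
u_c=\tfrac14\,g\,t_b\,\pi|_{K_c},\qquad a_c=u_c+\sum_{n\geq1}2^{-n-2}s_{\nu_n(c)} .
\end{equation}
Note that $\|a_c\|\leq1/2$ and that $u_c$ has separable range. If $c'\neq c$, then $\nu_n(c')\neq\nu_n(c)$ for all large $n$.

Let $X_{\xi+1}$ be the quotient of $X_\xi\oplus_1\ell_1(\mathcal C_\xi,P)$ by the closed span of the vectors $(-a_ck,\,k^{(c)})$, for $c\in\mathcal C_\xi$ and $k\in K_c$. Here $k^{(c)}$ is $k$ placed in the summand $c$. Since $\|a_c\|\leq1$, the natural map from $X_\xi$ to $X_{\xi+1}$ is isometric, and we treat it as an inclusion. The summand $c$ gives a contraction
$$j_c:P\to X_{\xi+1}\quad\text{with}\quad j_c|_{K_c}=a_c .$$
The space $X_{\xi+1}$ has the usual push-out property. If $\psi$ is a contraction on $X_\xi$, and $\psi_c$, $c\in\mathcal C_\xi$, are contractions on $P$ with $\psi_c|_{K_c}=\psi a_c$, then $\psi$ has a unique extension to $X_{\xi+1}$ with $\psi j_c=\psi_c$, and this extension is a contraction.

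Let $G$ act on cells by $h(g,\eta)=(hg,\eta)$. Then $a_{hc}=ha_c$, so the action of $G$ extends isometrically to $X_{\xi+1}$ by $hj_c=j_{hc}$.

Finally let $X=\bigcup_{\xi<\omega_1}X_\xi$. It is complete, and each separable subspace lies in some $X_\xi$. Since $X$ contains $\ell_1(G,E)$, Proposition \ref{mainprop}(a) holds. By induction on $\xi$, every operator $\psi$ defined on $X$ satisfies
\begin{equation}\label{norm}
\|\psi\|=\max\Big(\|\psi|_{X_0}\|,\ \sup_c\|\psi j_c\|\Big).
\end{equation}

\subsection{Saturated sets of cells}

For a set $\Lambda$ of cells, let $X[\Lambda]$ be the closed span of $X_0$ and the spaces $j_cP$, $c\in\Lambda$. Let $\Lambda_{<\xi}$ be the set of cells in $\Lambda$ of rank less than $\xi$. We call $\Lambda$ {\em saturated} if $a_cK_c\subset X[\Lambda_{<\xi}]$ for each $c\in\Lambda$ of rank $\xi$. Since $a_c-u_c$ maps into $X_0$, this is the same as $u_cK_c\subset X[\Lambda_{<\xi}]$.

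Unions of saturated sets are saturated. Each $u_cK_c$ is separable, so it is contained in $X[\Lambda]$ for a countable set $\Lambda$ of cells of lower rank than $c$. Closing off in $\omega$ steps, we see that every separable subspace of $X$ is contained in $X[\Lambda]$ for some countable saturated $\Lambda$.

Let $\Lambda$ be saturated, and let $\psi_0:X_0\to Z$ and $\psi_c:P\to Z$, $c\in\Lambda$, be contractions. We call them {\em compatible} if the following holds for each $\xi$: every operator $\psi:X[\Lambda_{<\xi}]\to Z$ which extends $\psi_0$ and satisfies $\psi j_{c'}=\psi_{c'}$ for all $c'\in\Lambda_{<\xi}$ also satisfies $\psi a_c=\psi_c|_{K_c}$ for all $c\in\Lambda$ of rank $\xi$.

\begin{lemma}\label{ext} Let $\psi_0$, $(\psi_c)_{c\in\Lambda}$ be compatible, and let $Z$ be a subspace of $\ell_\infty(I)$. There is a contraction $\psi:X\to\ell_\infty(I)$ extending $\psi_0$, with $\psi j_c=\psi_c$ for $c\in\Lambda$ and $\|\psi j_c\|\leq1/2$ for $c\notin\Lambda$. In particular $\psi$ maps $X[\Lambda]$ into $Z$.
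\end{lemma}

\begin{proof} We define $\psi$ on $X_\xi$ by recursion, extending by continuity at limit ordinals. Assume it is defined on $X_\xi$ and let $c\in\mathcal C_\xi$. If $c\in\Lambda$, then $\psi_c$ extends $\psi a_c$, by compatibility. If $c\notin\Lambda$, use the injectivity of $\ell_\infty(I)$ to extend $\psi a_c$ to an operator $\psi_c$ on $P$ of norm at most $1/2$. The push-out property then defines $\psi$ on $X_{\xi+1}$.
\end{proof}

The estimate in the next lemma is a form of the basic inequality of Bourgain and Pisier \cite{BP}.

\begin{lemma}\label{growth} \
\begin{itemize}
\item[(a)] If $\Lambda$ is saturated, each $x\in X[\Lambda]$ can be written $x=x_0+\sum_{c\in\Lambda}j_cp_c$, with $x_0\in X_0$ and $\sum_c\|p_c\|<\infty$.
\item[(b)] Let $\Lambda_1\subset\cdots\subset\Lambda_n$ be saturated and let $x_1,\ldots,x_n\in X$, with $x_k\in X[\Lambda_{k+1}]$ for $k<n$. Then for some choice of signs
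$$\Big\|\sum_{k=1}^n\pm x_k\Big\|\geq\frac12\sum_{k=1}^n\dist(x_k,X[\Lambda_k]).$$
\end{itemize}
\end{lemma}

\begin{proof} Let $\Lambda$ be saturated and let $f$ be a functional on $X[\Lambda]$ such that $f|_{X_0}$ and all $fj_c$, $c\in\Lambda$, are contractions. These maps are compatible. By Lemma \ref{ext}, $f$ extends to a functional $\tilde f$ on $X$ of norm at most $1$, with $\|\tilde fj_c\|\leq1/2$ for $c\notin\Lambda$.

In particular $\|f\|\leq1$. So the natural map from $X_0\oplus_1\ell_1(\Lambda,P)$ to $X[\Lambda]$ has an isometric adjoint, and is onto. This proves (a).

For (b), let $x\in X[\Lambda]$ and $y\in X$. Choose $f$ of norm at most $1$ with $f(x)=\|x\|$. Choose $h\in X^*$ of norm at most $1$, vanishing on $X[\Lambda]$, with $h(y)=\dist(y,X[\Lambda])$. By \eqref{norm}, both $\tilde f+h/2$ and $\tilde f-h/2$ have norm at most $1$. Evaluating them at $x+y$ and $x-y$ respectively and adding, we get
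$$\|x+y\|+\|x-y\|\geq2\|x\|+\dist(y,X[\Lambda]).$$
Now choose the signs one at a time, using this inequality with $\Lambda=\Lambda_k$, $x=\sum_{i<k}\pm x_i$ and $y=x_k$.
\end{proof}

\subsection{The space $X$ does not contain $\ell_\infty$}

For infinite $M\subset\N$ we view $\ell_\infty(M)$ as a subspace of $\ell_\infty$. We shall use the following remark twice. Let $(M_\zeta)_{\zeta<\omega_1}$ be an almost disjoint family of infinite subsets of $\N$, and let $z_\zeta$ be in the unit ball of $\ell_\infty(M_\zeta)$. Then any finitely many of the $z_\zeta$ can be made disjointly supported by deleting finitely many coordinates.

\begin{lemma}\label{count} For each operator $J:\ell_\infty\to X$ there are an infinite $M\subset\N$ and a countable saturated $\Lambda$ with $J\ell_\infty(M)\subset X[\Lambda]$.
\end{lemma}

\begin{proof} Suppose not. Choose a countable saturated $\Lambda_0$ with $Jc_0\subset X[\Lambda_0]$. By recursion we obtain an increasing chain $(\Lambda_\zeta)_{\zeta<\omega_1}$ of countable saturated sets, and vectors $z_\zeta$ in the unit ball of $\ell_\infty(M_\zeta)$, such that
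$$Jz_\zeta\in X[\Lambda_{\zeta+1}]\setminus X[\Lambda_\zeta].$$
For some $\epsilon>0$, the distance from $Jz_\zeta$ to $X[\Lambda_\zeta]$ exceeds $\epsilon$ for infinitely many $\zeta$. Take $n$ of these vectors and make them disjointly supported. This changes each $Jz_\zeta$ by a vector of $X[\Lambda_0]$. Lemma \ref{growth}(b) then gives $\|J\|\geq n\epsilon/2$, which is false for large $n$.
\end{proof}

The next lemma is where the branches are used. Let $q:X\to X/X_0$ be the quotient map.

\begin{lemma}\label{sep} If $\Lambda$ is countable and saturated and $J:\ell_\infty\to X[\Lambda]$ is an operator, then $qJ$ has separable range.
\end{lemma}

\begin{proof} Let $\mathcal N$ be the countable set of nodes $\nu_n(c)$, for $c\in\Lambda$ and $n\geq1$. Put $m(\nu,c)=2^{-n-2}$ if $\nu=\nu_n(c)$, and $m(\nu,c)=0$ if $\nu$ is none of the nodes $\nu_n(c)$.

For $c\in\Lambda$ of rank $\xi$, the separable space $u_cK_c$ is contained in the closed span of countably many vectors. We may take each of them to be either a vector $x\in X_0$ or a vector $j_{c'}p$ with $c'\in\Lambda_{<\xi}$ and $p\in P$. Fix such vectors for each $c\in\Lambda$. Choose a countable $\Gamma\subset\Omega$ which supports all these $p$, and all $\theta_\nu x$ for these $x$ and for $\nu\in\mathcal N$. Let $\Pi$ be the projection on $P=\ell_1(\Omega)$ which deletes the coordinates in $\Gamma$.

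For fixed $\nu\in\mathcal N$, the contractions
$$\psi_0=\Pi\theta_\nu,\qquad\psi_c=m(\nu,c)\Pi\quad(c\in\Lambda)$$
are compatible. Indeed, let $\psi$ be as in the definition of compatibility and let $c\in\Lambda$ have rank $\xi$. Then $\psi$ vanishes on the vectors chosen for $c$, so $\psi u_c=0$. By \eqref{attach} it follows that $\psi a_c=m(\nu,c)\Pi|_{K_c}$.

Lemma \ref{ext} now gives operators $\Psi_\nu:X[\Lambda]\to P$ with $\Psi_\nu|_{X_0}=\Pi\theta_\nu$ and $\Psi_\nu j_c=m(\nu,c)\Pi$. Each $\Psi_\nu J$ maps $\ell_\infty$ into $\ell_1(\Omega)$, and is compact. So there is a countable $\Gamma'\supset\Gamma$ such that all $\Psi_\nu J$, $\nu\in\mathcal N$, map into $\ell_1(\Gamma')$.

Let $x$ be in the range of $J$, and write $x=x_0+\sum_{c\in\Lambda}j_cp_c$ by Lemma \ref{growth}(a). Since $\Psi_\nu x\in\ell_1(\Gamma')$,
$$\theta_\nu x_0+\sum_{c'\in\Lambda}m(\nu,c')p_{c'}\in\ell_1(\Gamma')\qquad(\nu\in\mathcal N).$$
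Fix $c\in\Lambda$ and take $\nu=\nu_n(c)$. Then $\theta_\nu x_0\in K_c$, and all nonzero coefficients $m(\nu,c')$ equal $2^{-n-2}$. Thus
$$\sum_{c'\in\Lambda,\ \nu_n(c')=\nu_n(c)}p_{c'}\ \in\ K_c+\ell_1(\Gamma').$$
As $n\to\infty$ the left side tends to $p_c$, because each $c'\neq c$ eventually leaves the sum and $\sum\|p_{c'}\|<\infty$. So $p_c$ is in the closure of $K_c+\ell_1(\Gamma')$. Now $qj_c=qu_c$ on $K_c$. Hence $qx$ lies in the closed span of the spaces $qu_cK_c$ and $qj_c\ell_1(\Gamma')$, $c\in\Lambda$. This space is separable and does not depend on $x$.
\end{proof}

\begin{prop}\label{nolinf} $X$ does not contain $\ell_\infty$.\end{prop}

\begin{proof} Suppose $J:\ell_\infty\to X$ is an embedding. By Lemmas \ref{count} and \ref{sep} we may assume that $qJ$ has separable range. We conclude by a standard three-space argument, compare \cite{CG}.

By (F2), $\|qJ\delta_n\|\to0$. Choose an infinite set $M$ and vectors $y_n\in X$, $n\in M$, with $qy_n=qJ\delta_n$ and with $\sum\|y_n\|$ so small that $z\mapsto Jz-\sum_nz_ny_n$ is an embedding of $\ell_\infty(M)$. Replacing $J$ by this map, we may assume that $qJ$ has separable range and vanishes on $c_0$.

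By Lemma \ref{base}, $qJ$ is nonzero on each $\ell_\infty(M_\zeta)$. Pick $z_\zeta$ in the unit ball of $\ell_\infty(M_\zeta)$ with $qJz_\zeta\neq0$. By separability there is $y\neq0$ such that $\|qJz_\zeta-y\|\leq\|y\|/2$ for infinitely many $\zeta$. The sum of $n$ of these vectors $qJz_\zeta$ has norm at least $n\|y\|/2$. It also has norm at most $\|J\|$, since the $z_\zeta$ are disjointly supported modulo $c_0$. This is a contradiction.
\end{proof}

\subsection{Operators on $X$}

\begin{lemma}\label{many} For each $T\in L(X)$ there are $r\in\ell_1(G)$ and $D\subset\lambda$ with $|D|=\lambda$ such that $T-r$ vanishes on $e_\alpha V_0$ for all $\alpha\in D$.
\end{lemma}

\begin{proof} We first show that $TW\subset X[\Lambda]$ for some saturated $\Lambda$ with $|\Lambda|\leq\mu$. Since $|V|=\mu$, it is enough to find, for each fixed $y\in V$, such a set with $Te_\alpha y\in X[\Lambda]$ for all $\alpha$.

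If there is none, we obtain by recursion an increasing chain $(\Lambda_\zeta)_{\zeta<\lambda}$ of saturated sets of cardinality at most $\mu$, and ordinals $\alpha_\zeta$, with
$$Te_{\alpha_\zeta}y\in X[\Lambda_{\zeta+1}]\setminus X[\Lambda_\zeta].$$
The $\alpha_\zeta$ are distinct. For some $\epsilon>0$, the distance from $Te_{\alpha_\zeta}y$ to $X[\Lambda_\zeta]$ exceeds $\epsilon$ for $\lambda$ many $\zeta$. By Lemma \ref{upper}(b), $n$ of the corresponding $\alpha_\zeta$ form a set satisfying \eqref{c0}. Lemma \ref{growth}(b) gives $\|T\|\,\|y\|\geq n\epsilon/2$, which is false for large $n$. So $\Lambda$ exists.

Each space $a_cK_c$ has cardinality at most $\cc$, and vectors of $W$ have countable support. Since $|\Lambda|\leq\mu$, there is $\beta<\lambda$ with the following property. For each $c\in\Lambda$ of rank $\xi$, the space $a_cK_c$ is contained in the closed span of
$$\ell_1(G,E),\qquad e_\alpha V\ \ (\alpha<\beta),\qquad j_{c'}P\ \ (c'\in\Lambda_{<\xi}).$$
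Let $\psi_0$ be the natural projection of $X_0$ onto the coordinates $\alpha\geq\beta$ of $W$, and let $\psi_c=0$ for $c\in\Lambda$. By the choice of $\beta$ these maps are compatible, so they define an operator $Q:X[\Lambda]\to W$.

The range of $Id-Q$ is contained in the closed span of $\ell_1(G,E)$, the $e_\alpha V$ for $\alpha<\beta$, and the $j_cP$ for $c\in\Lambda$. This space has cardinality at most $\mu$. By Lemma \ref{upper}(c) and $|V_0|=\mu$, the operators $T$ and $QT$ agree on $e_\alpha V_0$ for almost all $\alpha$. It remains to apply Proposition \ref{rigid} to $QT|_W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}] We already have (a), and $X\in N_\infty$ by Proposition \ref{nolinf}. Let $T\in L(X)$, let $r$ and $D$ be given by Lemma \ref{many}, and put $S=T-r$.

Let $Z$ be a separable subspace of $X$, contained in $X_\xi$ say. Since $Z$ embeds isometrically into $\ell_\infty$, there is $b\in I_\xi$ such that $t_b$ is an isometry from $H_b$ onto $Z$. Choose $b<\alpha_1<\alpha_2<\cdots$ with all $\alpha_n\in D$, and consider the cell $c=(1,(b,\alpha_1,\alpha_2,\ldots))$. The map $s_{\nu_n(c)}$ takes values in $e_{\alpha_n}V_0$, where $S$ vanishes. So by \eqref{attach},
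$$Sj_ck=Sa_ck=\tfrac14\,St_b\pi k\qquad(k\in K_c).$$
Since $\ker\pi\subset K_c$, the operator $Sj_c$ vanishes on $\ker\pi$. Hence $Sj_c=\tilde S\pi$ for an operator $\tilde S:\ell_\infty\to X$, and
$$S|_Z=4\,\tilde S\,t_b^{-1}.$$
As $X\in N_\infty$, (F1) and (F2) show that $\tilde S$ is weakly compact and strictly singular. Thus $S$ has both properties on every separable subspace of $X$. So $S$ is strictly singular, and it is weakly compact by the Eberlein-\v Smulian theorem.
\end{proof}

\section{Comments and problems}

Let $A$ be as in Theorem \ref{main}. An operator ideal with space ideal $A$ contains at most one of the ideals $U_\chi$, and $\kappa$ is arbitrary. So given any set-indexed family of operator ideals with space ideal $A$, there is another such ideal which is contained in none of them. For finite dimensional spaces, this says that the proper ideals have no cofinal set-indexed subfamily, which strengthens the theorem of \cite{F}.

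We have not solved Problem \ref{prob} for every space ideal. Our results give no negative answer when each space in $N_\infty$ embeds into a member of $A$, and Theorem \ref{sharp} shows that positive answers occur in that range. Among injective space ideals, the only undecided ones are those strictly larger than $N_\infty$, other than the class of all spaces.

\begin{quest} Let $A$ be an injective space ideal with a largest operator ideal. Does every space outside $A$ contain an injective Banach space which is outside $A$?
\end{quest}

By Theorem \ref{sharp}(b) the answer is positive when $\ell_\infty\notin A$.

Theorem \ref{main} also restricts the space ideals $A$ which are stable under quotients. If such an $A$ has a largest operator ideal, then it contains every $\ell_\infty(I)$. Indeed $\ell_\infty(I)$ is a quotient of some $\ell_1(I')$, the space $\ell_1(I')$ embeds into a member of $A$, and the quotient map extends to that member. We do not know whether the exact dual of Theorem \ref{main} holds.

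\begin{quest} Let $A$ have a largest operator ideal. Is every space with no complemented copy of $\ell_1$ a quotient of a member of $A$?
\end{quest}

Finally, the space $X$ has density greater than $\cc$ even when $E$ is separable. So Theorem \ref{indec} does not answer the question, stated in \cite{AR}, of whether every separable space not containing $c_0$ embeds into a separable indecomposable space.

\begin{thebibliography}{99}

\bibitem{AG} P. Aiena, M. Gonz\'alez, {\em Examples of improjective operators}, Math. Z. 233 (2000), 471--479.

\bibitem{AH} S.A. Argyros, R.G. Haydon, {\em Bourgain-Delbaen $\mathcal L^\infty$-spaces, the scalar-plus-compact property and related problems}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{AR} S.A. Argyros, Th. Raikoftsalis, {\em The cofinal property of the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier 62 (2012), 1--45.

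\bibitem{BP} J. Bourgain, G. Pisier, {\em A construction of $\mathcal L_\infty$-spaces and related Banach spaces}, Bol. Soc. Brasil. Mat. 14 (1983), 109--123.

\bibitem{CG} J.M.F. Castillo, M. Gonz\'alez, {\em Three-space problems in Banach space theory}, Lecture Notes in Mathematics 1667, Springer, 1997.

\bibitem{CoG} A.L.S. Corner, R. G\"obel, {\em Prescribing endomorphism algebras, a unified treatment}, Proc. London Math. Soc. (3) 50 (1985), 447--479.

\bibitem{F} V. Ferenczi, {\em There is no largest proper operator ideal}, Math. Ann. 387 (2023). References are to arXiv:2005.07672, May 2020.

\bibitem{GM} W.T. Gowers, B. Maurey, {\em Banach spaces with small spaces of operators}, Math. Ann. 307 (1997), 543--568.

\bibitem{K} P. Koszmider, {\em Banach spaces of continuous functions with few operators}, Math. Ann. 330 (2004), 151--183.

\bibitem{KSS} P. Koszmider, S. Shelah, M. \'Swi\c{e}tek, {\em There is no bound on sizes of indecomposable Banach spaces}, Adv. Math. 323 (2018), 745--783.

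\bibitem{KS} P. Koszmider, Z. Silber, {\em On subspaces of indecomposable Banach spaces}, arXiv:2408.12382.

\bibitem{LT} J. Lindenstrauss, L. Tzafriri, {\em Classical Banach spaces I}, Springer, 1977.

\bibitem{LA} J. L\'opez-Abad, {\em A Bourgain-Pisier construction for general Banach spaces}, J. Funct. Anal. 265 (2013), 1423--1441.

\bibitem{P} A. Pietsch, {\em Operator ideals}, North-Holland, 1980.

\bibitem{Ri} A. Rinot, {\em Complicated colorings}, Math. Res. Lett. 21 (2014), 1367--1388.

\bibitem{Ro} H.P. Rosenthal, {\em On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. 37 (1970), 13--36.

\bibitem{Sh} S. Shelah, {\em Colouring and non-productivity of $\aleph_2$-c.c.}, Ann. Pure Appl. Logic 84 (1997), 153--174.

\bibitem{SS} S. Shelah, J. Stepr\=ans, {\em A Banach space on which there are few operators}, Proc. Amer. Math. Soc. 104 (1988), 101--105.

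\bibitem{W} H.M. Wark, {\em A non-separable reflexive Banach space on which there are few operators}, J. London Math. Soc. (2) 64 (2001), 675--689.

\end{thebibliography}
\end{document}
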